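\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\scrX}{\mathscr{X}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\frakA}{\mathfrak{a}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Lip}{\mathrm{Lip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Non-isotropic random walks in higher rank]
{Martin compactifications and local limit theorems\\ for non-isotropic random walks in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

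\begin{abstract}
Let $\Gamma$ be a cocompact lattice in a real or non-Archimedean simple group of rank at least three. For an open set of finitely supported random walks on $\Gamma$, we prove a local limit theorem with Bougerol's exponent and find the asymptotics of the Green function at the spectral radius, uniformly in all directions. We also determine the Martin compactification there; its minimal part is the Furstenberg boundary. On a Bruhat--Tits building the same results hold for every lattice-invariant walk close to an isotropic one. The walks need not be symmetric. The proof combines exponential mixing and the Gindikin--Karpelevich formula with a renormalization of the resolvent.
\end{abstract}

\maketitle

\section*{Introduction}
This paper concerns random walks on spaces of higher rank whose only symmetries come from a lattice. We first recall what is known in the two neighbouring situations: walks with a large group of symmetries, and lattices of rank one.

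Consider a symmetric space or an affine building of rank $r$. Let $\Phi^{++}$ be its set of indivisible positive roots and put
\[
 d=r+2|\Phi^{++}|.
\]
A walk is \emph{isotropic} if its transition function depends only on the vectorial distance, and such walks are diagonalized by the spherical Fourier transform. Their return probabilities behave like $\varrho^n n^{-d/2}$, where $\varrho$ is the spectral radius. This is due to Bougerol \cite{Bo} for Lie groups; for buildings see Cartwright--Woess \cite{CW} and Parkinson \cite{Pa07}. Their Green functions were studied by Anker--Ji \cite{AJ} and Trojan \cite{Tr}. On this basis Guivarc'h--Ji--Taylor \cite{GJT}, for symmetric spaces, and R\'emy--Trojan \cite{RT}, for buildings, determined the Martin compactifications.

A finitely supported walk on a lattice is almost never isotropic. In rank one, hyperbolicity replaces the Fourier transform. For symmetric walks the Martin boundary at the spectral radius is the visual boundary, and the local limit theorem holds with exponent $d/2=3/2$. This was proved by Lalley \cite{La} for free groups, by Gou\"ezel--Lalley \cite{GL} for surface groups and by Gou\"ezel \cite{Go} for all hyperbolic groups. The introduction of \cite{Go} raises the problem of obtaining Bougerol's exponent on cocompact lattices of general semisimple groups. In higher rank the Ancona inequalities behind these proofs are not available. Apart from isotropic walks on buildings, we know of no earlier finitely supported walk on a lattice in a simple group of higher rank for which this exponent has been established or the Martin boundary has been found. We do both for an open set of walks on every cocompact lattice of rank at least three.

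Let $\FF$ be a local field, Archimedean or not, of characteristic different from $2$. Let $\mathbf G$ be a connected almost simple $\FF$-group of $\FF$-rank $r\geqslant3$, and let $\Gamma$ be a cocompact lattice in $\mathbf G(\FF)$. Denote by $\scrX$ the symmetric space or the Bruhat--Tits building, by $o$ its origin (Section \ref{ss:not}), by $\sigma$ the vectorial distance and by $\Omega$ the maximal (Furstenberg) boundary. Let $\nu_x$ be the probability measure on $\Omega$ invariant under the stabilizer of $x$, and put
\[
 e_\omega(x,y)=\Big(\frac{\mathrm d\nu_y}{\mathrm d\nu_x}(\omega)\Big)^{1/2},
 \qquad \nu_{x,y}(\mathrm d\omega)=e_\omega(x,y)\,\nu_x(\mathrm d\omega).
\]
We use the same notation on $\Gamma$ through the orbit map $\gamma\mapsto\gamma o$, and then $o$ stands for the identity. For a walk with transition probabilities $p(n;x,y)$ and spectral radius $\varrho$, set
\[
 G_\varrho(x,y)=\sum_{n\geqslant0}\varrho^{-n}p(n;x,y),\qquad K_\varrho(x,y)=\frac{G_\varrho(x,y)}{G_\varrho(o,y)}.
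\]
A function $f$ is \emph{$\varrho$-harmonic} if $\sum_yp(x,y)f(y)=\varrho f(x)$ for all $x$.

\begin{maintheorem}\label{th:A}
There is a symmetric probability measure $\mu_0$ on $\Gamma$, with finite generating support, having the following property. Let $B\supseteq\operatorname{supp}\mu_0$ be finite, let $\mu$ be any probability measure on $B$ sufficiently close to $\mu_0$, and let $p(x,y)=\mu(x^{-1}y)$. Then there are constants $c_1,c_2>0$ and positive continuous $\Gamma$-invariant functions $\psi,\psi'$ on $\Gamma\times\Omega$ such that, with
\[
 \Xi_p(x,y)=\int_\Omega\psi(x,\omega)\,\psi'(y,\omega)\,\nu_{x,y}(\mathrm d\omega),
\]
the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item \emph{[Local limit theorem]} For all $x,y$,
\[
 p(n;x,y)\sim c_1\,\varrho^n\,n^{-d/2}\,\Xi_p(x,y)\qquad\text{as }n\to\infty.
\]
\item \emph{[Green function]} Uniformly as $|\sigma(x,y)|\to\infty$,
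\[
 G_\varrho(x,y)\sim c_2\,|\sigma(x,y)|^{2-d}\,\Xi_p(x,y).
\]
\item \emph{[Harmonic functions]} Put $K_\omega(x)=e_\omega(o,x)\psi(x,\omega)/\psi(o,\omega)$. The map $\omega\mapsto K_\omega$ is a $\Gamma$-equivariant homeomorphism from $\Omega$ onto the minimal Martin boundary at $\varrho$. Every positive $\varrho$-harmonic function equals $\int K_\omega\,\mathsf m(\mathrm d\omega)$ for a unique finite measure $\mathsf m$.
\item \emph{[Martin compactification]} A sequence $(y_n)$ tending to infinity converges in the Martin compactification at $\varrho$ if and only if the probability measures
\[
 \mathsf m_{y_n}=\Xi_p(o,y_n)^{-1}\,\psi(o,\cdot)\,\psi'(y_n,\cdot)\,\nu_{o,y_n}
\]
converge weakly. If their limit is $\mathsf m$, then $K_\varrho(\cdot,y_n)\to\int K_\omega\,\mathsf m(\mathrm d\omega)$.
\end{enumerate}
\end{maintheorem}

The measure $\mu_0$ is explicit: take a high convolution power of an isotropic kernel, restrict it to $\Gamma$ and normalize. On a building one can also perturb any isotropic walk directly.

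\begin{maintheorem}\label{th:B}
Let $\FF$ be non-Archimedean, and let $V$ be the set of vertices of $\scrX$ whose type occurs in $\Gamma o$. Let $p_0$ be an isotropic, irreducible, aperiodic walk of finite range on $V$. For every $\ell$ there is $\varepsilon>0$ such that each $\Gamma$-invariant transition function $p$ on $V$ of range at most $\ell$ with $|p-p_0|\leqslant\varepsilon$ satisfies {\rm(i)--(iv)}, with $\psi,\psi'$ defined on $V\times\Omega$.
\end{maintheorem}

For $p=p_0$ the functions $\psi,\psi'$ are constant, and (iv) describes the compactification found in \cite{RT} at the bottom of the spectrum. The lattices of Cartwright and Steger \cite{CS} act simply transitively on vertices. For them Theorem \ref{th:B} applies to all nearest neighbour walks with almost equal weights.

Statement (ii) is a rigidity property of higher rank. Up to bounded factors, $G_\varrho$ does not change when the walk is perturbed. This is false for nearest neighbour walks on free groups. Some restriction on the walk is also necessary in higher rank. Indeed, if $\mu(\gamma)\geqslant1/3$ then $G_\varrho(o,\gamma^n)\geqslant3^{-n}$, which contradicts (ii) when $\gamma$ has a large translation length.

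Here is the idea of the proof. Let $W$ be a $\Gamma$-invariant kernel of range $L$ whose isotropic part vanishes. Let an isotropic walk run for a time $R^2$ before and after one application of $W$, at a point $z$, and fix the two endpoints. Seen from $z$, the directions of the endpoints usually have almost the same vertex at infinity of some type $i$. Then $z$ can slide along a long piece of a horospherical orbit, and $W$ averages out by mixing. For each type this fails with probability about $L/R$. The Gindikin--Karpelevich formula shows that the $r$ failures behave like independent events. Hence the effect of $W$ is of order about $(L/R)^3$, which is smaller than the spectral scale $(L/R)^2$. We then remove the frequencies one scale at a time, and the non-isotropic part of the effective operator tends to zero.

The last step uses the smooth Feshbach map and the nested discs of Bach--Chen--Fr\"ohlich--Sigal \cite{BCFS}. The general picture, a weak disorder that disappears at large scales from dimension three on, recalls Bricmont--Kupiainen \cite{BK}. In rank two our averaging argument is exactly borderline, so that case, and with it the exotic buildings, is not covered. We do not treat parameters above the spectral radius.

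\subsection*{Choices and conventions}
Symmetric spaces and buildings are treated together; on a building, integrals over vertices are sums. The letters $C,c$ denote positive constants which may change from line to line. The assumption on the characteristic is used only to quote \cite{Oh}.

\subsection*{Structure of the paper}
Section \ref{s:1} collects the spherical analysis that we need. Section \ref{s:2} proves the averaging estimate, and Section \ref{s:3} carries out the renormalization. Statements (i) and (ii) of both theorems are proved in Section \ref{s:4}, and statements (iii) and (iv) in Section \ref{s:5}.

\section{Spherical analysis and invariant kernels}\label{s:1}

\subsection{Notation}\label{ss:not}
Identify an apartment (a maximal flat) of $\scrX$ with a Euclidean space $\frakA$ with origin $o$. In a building, $o$ is a special vertex. In type $\mathrm{BC}_r$ we choose, among the two types of special vertices, the one giving Macdonald's standard case \cite{Mac,Pa06}.

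Let $K$ be the stabilizer of $o$, and let $G^+$ be the normal subgroup of $\mathbf G(\FF)$ generated by the unipotent radicals of parabolic subgroups. The quotient by $G^+$ is compact and abelian \cite[I.2.3]{Mar}, so
\[
 G=\Gamma G^+K
\]
is an open subgroup of finite index. Put $V=Go$. We fix an invariant measure on $V$, the counting measure in the discrete case, and the Haar measure on $G$ which projects to it.

Let $\Lambda\subseteq\frakA$ be the group of translations induced by $G$, and let $a_\lambda\in G$ induce $\lambda$. Thus $\Lambda$ is $\frakA$ or a lattice. The vectorial distance takes values in the dominant cone $\Lambda^+$ and parametrizes the $G$-orbits on $V\times V$. Its norm is the distance in $\scrX$, and $\sigma$ is $1$-Lipschitz in each variable.

Let $\alpha_1,\dots,\alpha_r$ be the simple roots and put $D=|\Phi^{++}|$. Let $\omega_0\in\Omega$ be the positive chamber, $P$ its stabilizer and $N$ the unipotent radical of $P$. Let $P_i\supset P$ be the maximal parabolic subgroup whose unipotent radical $N_i$ contains the root group of $\alpha_i$. We write $[x,\omega]$ for the sector from $x$ to $\omega$ and $\chi(\lambda)$ for the modulus of $a_\lambda$ on $N$. If $h(x,y;\omega)\in\Lambda$ is the vectorial Busemann cocycle, equal to $\sigma(x,y)$ when $y\in[x,\omega]$, then $e_\omega(x,y)=\chi^{1/2}(h(x,y;\omega))$. We abbreviate $e_\omega(x)=e_\omega(o,x)$. By the cocycle relation,
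\begin{equation}\label{eq:nu}
 \nu_{x,y}(\mathrm d\omega)=e_\omega(z,x)\,e_\omega(z,y)\,\nu_z(\mathrm d\omega)\qquad\text{for every }z\in V.
\end{equation}

\subsection{The spherical transform}
Let $\TT$ be the dual group of $\Lambda$. It is $\frakA$ or a quotient torus of $\frakA$, and $|\theta|$ denotes the distance to $0$. The spherical functions
\[
 \varphi_\theta(x,y)=\int_\Omega e^{i\br{\theta,h(x,y;\omega)}}\,\nu_{x,y}(\mathrm d\omega),\qquad\theta\in\TT,
\]
depend only on $\sigma(x,y)$ and are Weyl invariant in $\theta$. Put $\Xi=\varphi_0$, so that $|\varphi_\theta|\leqslant\Xi$. A $G$-invariant kernel $F$ is called \emph{radial}, and is also viewed as a function on $\Lambda^+$. Its \emph{symbol} is $\widehat F(\theta)=\int F(o,y)\varphi_\theta(o,y)\dd y$. Radial kernels commute and their symbols multiply, so we identify them with their symbols. We use four known facts.
\begin{enumerate}[label=(S\arabic*)]
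\item\label{S1} $\Xi(\lambda)\asymp\chi^{-1/2}(\lambda)\prod_{\alpha\in\Phi^{++}}(1+\br{\alpha,\lambda})$. The image of $\mathrm dy$ under $\sigma(o,\cdot)$ is at most $C\chi(\lambda)\dd\lambda$.
\item\label{S2} $F(\lambda)=\int_\TT\widehat F(\theta)\overline{\varphi_\theta(\lambda)}\,\pi(\mathrm d\theta)$. The Plancherel measure $\pi$ has a density of at most polynomial growth, equal to $(c+o(1))\prod_{\alpha\in\Phi^{++}}\br{\alpha,\theta}^2$ as $\theta\to0$.
\item\label{S3} The Euclidean Fourier transform of a smooth Weyl invariant function on $\Lambda$ supported in $\{|\lambda|\leqslant\ell\}$ is the symbol of a kernel of range at most $\ell$.
\item\label{S4} As $t\to\infty$, uniformly for bounded $|\lambda|/\sqrt t$,
\[
 \int_\TT e^{-t|\theta|^2}\,\overline{\varphi_\theta(\lambda)}\,\pi(\mathrm d\theta)=t^{-d/2}\,\Xi(\lambda)\big(ce^{-|\lambda|^2/4t}+o(1)\big).
\]
\end{enumerate}
For \ref{S1} see \cite{An87} and \cite[Section 7.2]{RT}, and for \ref{S2} and \ref{S3} see \cite[Chapter IV]{He} and \cite{Mac,Pa06}. Fact \ref{S4} is contained in \cite[Section 5]{AJ} and \cite[Theorem A]{Tr}. The latter is stated for powers of an isotropic walk. This makes no difference, since changing a symbol by $o(t^{-d/2})$ in $L^1(\pi)$ changes the kernel by $o(t^{-d/2})\Xi$.

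\subsection{Algebras of kernels}
From now on all kernels are $\Gamma$-invariant. For a kernel $T$, let $T^\#$ be the smallest radial majorant of $|T|$. For $1\leqslant L\leqslant\infty$ put $\br\lambda_L=1+|\lambda|/L$ and
\[
 \|T\|_L=\int_VT^\#(o,y)\,\Xi(o,y)\,\br{\sigma(o,y)}_L^{d}\dd y.
\]
We omit the index when $L=\infty$. We work in the completion of the space of continuous kernels of finite range, with a unit adjoined if $V$ is not discrete. A radial kernel satisfies $Fe_\omega=\widehat F(0)e_\omega$, hence $F\Xi=\Xi F=\widehat F(0)\Xi$. Applying this to majorants gives
\begin{gather}
 \|ST\|_L\leqslant\|S\|_L\|T\|_L,\qquad |Te_\omega|\leqslant\|T\|\,e_\omega,\qquad |e_\omega T|\leqslant\|T\|\,e_\omega,\label{eq:alg}\\
 |F|\leqslant\Xi\,\br\sigma_L^{-d}\quad\Longrightarrow\quad|SFT|\leqslant\|S\|_L\|T\|_L\,\Xi\,\br\sigma_L^{-d}.\label{eq:pt}
\end{gather}
By Schur's test, $\|T\|$ bounds the norm of $T$ on $L^2(V)$. The \emph{isotropic part} of $T$ is the radial kernel
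\[
 \EE T(x,y)=\frac1{\operatorname{vol}(\Gamma\backslash G)}\int_{\Gamma\backslash G}T(gx,gy)\dd g.
\]
The projection $\EE$ does not increase the norms, and it commutes with multiplication by radial kernels on either side.

\subsection{Symbols at a given scale}
A smooth Weyl invariant function $f$ on $\TT$ is an \emph{$L$-symbol} if its derivatives of order $l$ are bounded by $C_{l,n}L^l(1+L|\theta|)^{-n}$ for all $l,n\geqslant0$. Estimates for $L$-symbols depend on the constants $C_{l,n}$ and never on $L\geqslant1$. The following proof uses a truncation due to Anker \cite{An91}.

\begin{lemma}\label{l:symb}
The kernel of an $L$-symbol $f$ satisfies, for every $n$ and for $|\lambda-\lambda'|\leqslant1$,
\[
 |f(\lambda)|\leqslant C_nL^{-d}\,\Xi(\lambda)\br\lambda_L^{-n},\qquad
 |f(\lambda)-f(\lambda')|\leqslant C_n|\lambda-\lambda'|^{1/2}L^{-d}\,\Xi(\lambda)\br\lambda_L^{-n}.
\]
In particular $\|f\|_L\leqslant C$.
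\end{lemma}
\begin{proof}
By \ref{S2} the kernel is at most $\Xi\int|f|\dd\pi\leqslant CL^{-d}\Xi$. Suppose $\ell=|\lambda|\geqslant L$. Multiply the Euclidean inverse transform of $f$ by a rescaled rotation invariant cutoff, equal to $1$ on the ball of radius $\ell/4$ and supported in the ball of radius $\ell/2$. This gives a symbol $f_1$ whose kernel vanishes at $\lambda$, by \ref{S3}. Now $f_1$ is the convolution of $f$ with a Schwartz function of width $1/\ell$, of integral one, whose higher moments vanish. Taylor's formula gives $|f-f_1|\leqslant C_n(L/\ell)^n(1+L|\theta|)^{-n}$. Integrating against $\pi$ proves the first estimate.

Since $h(o,\cdot\,;\omega)$ is $1$-Lipschitz, $|\varphi_\theta(\lambda)-\varphi_\theta(\lambda')|\leqslant C(1+|\theta|)|\lambda-\lambda'|\,\Xi(\lambda)$. Hence the difference of the kernel is at most $C|\lambda-\lambda'|L^{-d}\Xi(\lambda)$, and we take the geometric mean with the first estimate. The norm bound follows from \ref{S1}.
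\end{proof}

The Weyl group acts irreducibly on $\frakA$. So a radial kernel with $\|F\|_L<\infty$, $L<\infty$, satisfies
\[
 \widehat F(\theta)=\widehat F(0)-\beta(F)|\theta|^2+O(|\theta|^3),\qquad|\beta(F)|\leqslant L^2\|F\|_L.
\]
In the next two lemmas $\kappa$ is supported in a ball on which $|\theta|^2$ is smooth.

\begin{lemma}\label{l:taylor}
Let $\kappa$ be an $R$-symbol, let $F$ be radial and let $1\leqslant L\leqslant R$. Then
\[
 \big\|\kappa\big(F-\widehat F(0)+\beta(F)|\theta|^2\big)\big\|_R\leqslant C(L/R)^3\|F\|_L,\qquad
 \big\|\kappa\big(F-\widehat F(0)\big)\big\|_R\leqslant C(L/R)^2\|F\|_L.
\]
\end{lemma}
\begin{proof}
By superposition it suffices to treat $\widehat F(\theta)=\varphi_\theta(\lambda)/\Xi(\lambda)$, with $\br\lambda_L^d$ in place of $\|F\|_L$. Its derivatives of order $l$ are at most $|\lambda|^l$. If $|\lambda|\leqslant R$, the two expressions are therefore $R$-symbols multiplied by $(|\lambda|/R)^3$ and $(|\lambda|/R)^2$. If $|\lambda|>R$, each term has norm at most $C(|\lambda|/R)^d$.
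\end{proof}

\begin{lemma}\label{l:free}
If $\kappa$ is a $1$-symbol equal to $1$ near $0$, the kernel of $\kappa/|\theta|^2$ equals $(c+o(1))|\lambda|^{2-d}\,\Xi(\lambda)$ as $|\lambda|\to\infty$.
\end{lemma}
\begin{proof}
Write $\kappa/|\theta|^2=\int_0^\infty\kappa e^{-t|\theta|^2}\dd t$. The integrand is a $\max(1,\sqrt t)$-symbol. By Lemma \ref{l:symb}, the part $t\leqslant1$ is negligible. In the rest substitute $t=s|\lambda|^2$ and use \ref{S4}; Lemma \ref{l:symb} gives the dominating function $s^{-d/2}(1+s^{-1/2})^{-d}$.
\end{proof}

\section{The averaging estimate}\label{s:2}
This section contains the geometric part of the argument. What matters in the following statement is that the exponent exceeds $2$ and that the constant is independent of both scales.

\begin{theorem}\label{t:avg}
Let $1\leqslant L\leqslant R$, let $f_1,f_2$ be $R$-symbols and let $W$ be a kernel with $\EE W=0$. Then
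\[
 \|f_1Wf_2\|_R\leqslant C\,(L/R)^{5/2}\,\|W\|_L.
\]
\end{theorem}

We embed $G$ in a matrix group and use an operator norm $|\cdot|$ for which $K$ acts by isometries. Then $|g|\leqslant Ce^{C|\sigma(o,go)|}$, and $|\sigma(o,go)|\leqslant C|g-1|$ for $g$ near $1$.

\subsection{Equidistribution}
For a function $w$ on $\Gamma\backslash G$, let $\|w\|_\Lip$ be the least constant bounding $|w(g)|$ and $|w(gg')-w(g)|/|g'-1|$. Let $L^2_0\subset L^2(\Gamma\backslash G)$ be the orthogonal complement of the $G^+$-invariant functions. By Oh's theorem \cite{Oh}, the matrix coefficient of two $K$-finite unit vectors in $L_0^2$ is at most $C(n_1n_2)^{1/2}e^{-c|\sigma(o,go)|}$, where $n_1,n_2$ are the dimensions spanned by their $K$-translates. Convolution on $K$ approximates $w$ within $\delta\|w\|_\Lip$ by a function for which this dimension is $O(\delta^{-C})$. Optimizing in $\delta$ gives
\begin{equation}\label{eq:mix}
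 |\br{g\,w_1,w_2}|\leqslant Ce^{-c|\sigma(o,go)|}\,\|w_1\|_\Lip\|w_2\|_\Lip\qquad(w_1\in L^2_0).
\end{equation}
The next lemma follows by Margulis' thickening argument, as in \cite{KM}.

\begin{lemma}\label{l:equi}
For every integer $m\geqslant1$ there are probability measures $\eta$ on $N$ and $\eta_i$ on $N_i$, carried by elements moving $o$ by at most $Cm$, such that $\|\eta*\eta_i-\eta\|_{\mathrm{TV}}\leqslant Ce^{-m}$ and
\[
 \Big|\int w(gu)\,\eta_i(\mathrm du)\Big|\leqslant Ce^{-cm}\|w\|_\Lip\qquad(g\in G,\ w\in L^2_0).
\]
\end{lemma}
\begin{proof}
Choose $a$ in the split centre of the Levi factor of $P_i$ such that conjugation by $a$ expands $N_i$. Let $u\in N_i$ have a fixed compactly supported Lipschitz density, and let $\eta_i$ be the law of $a^mua^{-m}$. Let $q$ be an independent element of the opposite parabolic subgroup, with $|q-1|\leqslant\delta$ and with a density of Lipschitz norm $O(\delta^{-C})$. Since $|a^mqa^{-m}-1|\leqslant C\delta$, the integral differs by $O(\delta\|w\|_\Lip)$ from the mean of $w(ga^muqa^{-m})$. By cocompactness, the law of $\Gamma ga^muq$ has a density of Lipschitz norm $O(\delta^{-C})$, uniformly in $g$ and $m$. Apply \eqref{eq:mix} and take $\delta=e^{-c'm}$ with $c'$ small.

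For $\eta$, conjugate a fixed compactly supported Lipschitz density on $N$ by $a_\lambda^m$. Here $\lambda$ is fixed, and so deep in the positive chamber that $a_\lambda^{-m}(\operatorname{supp}\eta_i)a_\lambda^m$ lies within $Ce^{-m}$ of $1$ for all $i$.
\end{proof}

\subsection{Alignment}
For $\xi,\omega\in\Omega$, let $\mathsf d_i(\xi,\omega)$ be the least value of $|k-1|$ over those $k\in K$ for which $k\xi$ and $\omega$ have the same image in $G/P_i$. These are $K$-invariant pseudometrics, and together they define the topology of $\Omega$.

Fix $M\geqslant1$. We say that $x$ is \emph{$i$-aligned with $\omega$ at $o$} if $\br{\alpha_j,\sigma(o,x)}\geqslant M$ for all $j$, and $x\in[o,\xi]$ for some $\xi$ with $\mathsf d_i(\xi,\omega)\leqslant e^{-M}$. Alignment at the other points of $V$ is defined by $G$-invariance.

\begin{lemma}\label{l:align}
Let $x$ be $i$-aligned with $\omega_0$ at $o$. Let $v\in V$ and $u\in N_i$ be such that $v$ and $uo$ lie within distance $\ell\geqslant1$ of $o$. If $M\geqslant C\ell$, then $|\sigma(uv,x)-\sigma(v,x)|\leqslant e^{-\ell}$.
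\end{lemma}
\begin{proof}
We have $kx=qa_\lambda o=:x'$, where $k\in K$, $|k-1|\leqslant e^{-M}$, $q\in K\cap P_i$ and $\lambda=\sigma(o,x)$. The element $k$ moves $v$ and $uv$ by at most $Ce^{C\ell-M}$, so up to this error we may replace $x$ by $x'$. Next, $q^{-1}uq\in N_i$, and conjugation by $a_\lambda^{-1}$ contracts $N_i$ by a factor $Ce^{-cM}$. Hence $u$ moves $x'$ by at most $Ce^{C\ell-cM}$. Since $\sigma(uv,x')=\sigma(v,u^{-1}x')$, the lemma follows.
\end{proof}

The next lemma refines Harish-Chandra's estimate of $\Xi$. Each type in which $\omega$ stays away from the direction of $x$ saves one power of the distance.

\begin{lemma}\label{l:GK}
Let $x\in[o,\xi]$, $\lambda=\sigma(o,x)$ and $I\subseteq\{1,\dots,r\}$. Then
\[
 \nu_{o,x}\big\{\omega:\mathsf d_i(\xi,\omega)>e^{-M}\text{ for all }i\in I\big\}\leqslant C\,\chi^{-1/2}(\lambda)\,M^{|I|}\,(1+|\lambda|)^{D-|I|}.
\]
\end{lemma}
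\begin{proof}
Write $\iota(g)=\lambda'$ if $g\in Ka_{\lambda'}N$. We may assume that $\xi=w_0\omega_0$, where $w_0$ is the longest element of the Weyl group, so that $x=ao$ with $a=a_{w_0\lambda}$. Let $N^-$ be opposite to $N$. The measure $\nu_o$ is the image of $\chi^{-1}(\iota(u))\dd u$ under $N^-\ni u\mapsto\omega=u\omega_0$, and $\chi\circ\iota\geqslant1$ on $N^-$. The cocycle relation gives
\[
 h(o,x;\omega)=\iota(u)-\iota(a^{-1}ua)+w_0\lambda.
\]
Thus $\chi^{1/2}(\lambda)e_\omega(x)$ is at most $\chi^{1/2}(\iota(u))$. It is also at most $e^{C|\lambda|}$. Put $s=(1+|\lambda|)^{-1}$ and combine these bounds with exponents $1-s$ and $s$. We find that $\nu_{o,x}$ is at most $C\chi^{-1/2}(\lambda)$ times the image of
\begin{equation}\label{eq:GK}
 \chi^{-(1+s)/2}(\iota(u))\dd u.
\end{equation}

This image is the kernel of the intertwining operator attached to $w_0$. By the Gindikin--Karpelevich factorization \cite{Sch,Ca}, that operator is the product of $D$ intertwining operators of rank one, along a reduced word for $w_0$. Explicitly, up to a constant the image of \eqref{eq:GK} is the distribution of the last chamber of a gallery $\xi=\xi_0,\xi_1,\dots,\xi_D$ built as follows. If the $l$-th letter is the simple reflection $r_i$ and $\xi_{l-1}=kr_i\omega_0$ with $k\in K$, then $\xi_l=ku\omega_0$. Here $u$ runs over the root group of $-\alpha_i$, with the measure $\chi^{-(1+s_l)/2}(\iota(u))\dd u$, where $s_l\asymp s$.

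In rank one, the set $\{n\leqslant|\iota(u)|<n+1\}$ has mass $O(e^{-csn})$ for this measure, and on it $\mathsf d_i(\xi_{l-1},\xi_l)\leqslant Ce^{-cn}$. So one step has total mass $O(1/s)$, and the steps of length greater than $e^{-M}/D$ have mass $O(M)$. A step of type $i$ has length zero for $\mathsf d_j$, $j\ne i$. Hence, if $\mathsf d_i(\xi_0,\xi_D)>e^{-M}$ for all $i\in I$, at least $|I|$ different steps have length greater than $e^{-M}/D$. These galleries have mass $O(M^{|I|}s^{|I|-D})$.
\end{proof}

\subsection{Proof of Theorem \ref{t:avg}}
Split $W$ into the pieces $W_n$ supported on $n-1\leqslant|\sigma|<n$, $n\geqslant1$. Each has isotropic part zero. If $n>R$, then $\|W_n\|_R\leqslant C(L/R)^d\|W_n\|_L$, and \eqref{eq:alg} applies. It therefore suffices to show that
\begin{equation}\label{eq:goal}
 \|f_1Wf_2\|_R\leqslant C(n/R)^{5/2}\|W\|\qquad\text{if $W$ has range at most $n\leqslant R$.}
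\end{equation}
Put $m=\lceil C_1n^{5/6}R^{1/6}\rceil$ and $M=C_2m$, with large constants $C_1,C_2$. Then $m\geqslant C_1n$ and $M\leqslant CR$, and both $e^{-cm}$ and $(M/R)^3$ are $O((n/R)^{5/2})$. Let
\[
 \phi=R^{-d}\,\Xi\,\br\sigma_R^{-2d-1},\qquad\text{so that }\|\phi\|_R\leqslant C.
\]
Call $z$ \emph{bad} for $(x,y,\omega)$ if there is no $i$ such that both $x$ and $y$ are $i$-aligned with $\omega$ at $z$.

\smallskip\noindent\textbf{Step 1.} We show that for all $x,y,\omega$,
\begin{equation}\label{eq:step1}
 |f_1Wf_2(x,y)|\leqslant Ce^{-cm}\,\phi W^\#\phi\,(x,y)+C\|W\|\int_{z\text{ bad}}\phi(x,z)\phi(z,y)\dd z.
\end{equation}
For $v\in V$ within distance $n$ of $o$, define functions on $G$ by
\[
 F(g)=f_1(x,go)f_2(gv,y),\qquad F^*(g)=\phi(x,go)\phi(gv,y),\qquad w(g)=W(go,gv).
\]
Then $f_1Wf_2(x,y)=\int_V\int_GFw\dd g\dd v$. Since $n\leqslant R$, we have $W^\#\phi\leqslant C\|W\|\phi$. So it is enough to prove, after dividing $w$ by $W^\#(o,v)$, that
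\begin{equation}\label{eq:onev}
 \Big|\int_GFw\Big|\leqslant Ce^{-cm}\int_GF^*+C\int_{go\text{ bad}}F^*\qquad\text{when }|w|\leqslant1.
\end{equation}

First, $w\in L_0^2$. Indeed, its projection to the $G^+$-invariant functions is also invariant under the stabilizer of $v$ in $K$. As $K\cap G^+$ is transitive on $Kv$, the projection is $G^+K$-invariant. It is constant because $G=\Gamma G^+K$, and it vanishes because $\EE W=0$.

Next we smooth $w$ by averaging its right translates by elements $g'$ with $|g'-1|\leqslant\delta=e^{-c'm}$. This makes $\|w\|_\Lip\leqslant C\delta^{-C}$. If $c'$ is small, Lemma \ref{l:equi} gives
\begin{equation}\label{eq:cancel}
 \Big|\int w(gu'k)\,\eta_i(\mathrm du')\Big|\leqslant Ce^{-cm}\qquad(g\in G,\ k\in K).
\end{equation}
Each $g'$ moves $o$ and $v$ by at most $Ce^{Cn}\delta$, which is $O(\delta^{1/2})$ if $C_1$ is large. By Lemma \ref{l:symb}, the smoothing changes $\int Fw$ by $O(\delta^{1/4})\int F^*$.

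Choose $g_0$ with $g_0\omega_0=\omega$. The Haar measure of $G=g_0PK$ is the product of a left Haar measure on $P$ and the Haar measure of $K$. The former is invariant under right translation by $N$. Hence
\begin{equation}\label{eq:packet}
 \int_GFw=\int_K\int_{g_0P}\Big(\int_N(Fw)(guk)\,\eta(\mathrm du)\Big)\dd g\dd k,
\end{equation}
and the same formula holds for any integrable function and any probability measure on $N$. Those $g\in g_0P$ for which $guo$ is bad for $\eta$-almost all $u$ contribute at most the last term of \eqref{eq:onev}.

For every other $g$, there is an index $i$ such that $x$ and $y$ are $i$-aligned with $\omega$ at $gu_0o$ for a set of $u_0$ of positive $\eta$-measure. Take the least such $i$, and replace $\eta$ by $\eta*\eta_i$ in the inner integral of \eqref{eq:packet}. The total cost is at most $C\sum_i\|\eta*\eta_i-\eta\|_{\mathrm{TV}}\int F^*$.

Now translate by $(gu_0)^{-1}$, which sends $(gu_0o,\omega)$ to $(o,\omega_0)$. For $u_0,u\in\operatorname{supp}\eta$ and $u'\in\operatorname{supp}\eta_i$ we have $u_0^{-1}uu'k=u''u_0^{-1}uk$, where $u''\in N_i$ moves $o$ by $O(m)$. If $C_2$ is large, Lemmas \ref{l:align} and \ref{l:symb} apply to both factors of $F$ and give
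\[
 |F(guu'k)-F(guk)|\leqslant Ce^{-m/2}F^*(guk).
\]
Together with \eqref{eq:cancel}, this bounds the inner integral by $Ce^{-cm}\int F^*(guk)\,\eta(\mathrm du)$. This proves \eqref{eq:onev}, hence \eqref{eq:step1}.

\smallskip\noindent\textbf{Step 2.} The first term of \eqref{eq:step1} has norm at most $Ce^{-cm}\|W\|$. In the second, $\omega$ is at our disposal, and we average it against the probability measure $\nu_{x,y}/\Xi(x,y)$. This produces the radial kernel
\[
 \mathcal E(x,y)=\Xi(x,y)^{-1}\int_\Omega\int_{z\text{ bad}}\phi(x,z)\phi(z,y)\dd z\,\nu_{x,y}(\mathrm d\omega).
\]
In $\|\mathcal E\|_R$ the factors $\Xi(x,y)$ cancel, and we integrate over $y$ and $z$ with $x=o$. As $G$ is unimodular, we may instead integrate over $x$ and $y$ with $z=o$. By \eqref{eq:nu} and the triangle inequality for the weight, the variables separate:
\[
 \|\mathcal E\|_R\leqslant\sum_{I\subseteq\{1,\dots,r\}}b_I\,b_{I^c},\qquad b_I=\int_{V_I(\omega)}\phi(o,x)\,\br{\sigma(o,x)}_R^d\,e_\omega(x)\dd x.
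\]
Here $V_I(\omega)$ is the set of points which are $i$-aligned with $\omega$ at $o$ for no $i\in I$. By $K$-invariance $b_I$ does not depend on $\omega$, so we may average it against $\nu_o$. By \ref{S1}, the points with $\br{\alpha_j,\sigma(o,x)}<M$ contribute at most
\[
 CR^{-d}\int_{\br{\alpha_j,\lambda}<M}M^2(1+|\lambda|)^{2D-2}\br\lambda_R^{-d-1}\dd\lambda\leqslant C(M/R)^3.
\]
By \ref{S1} and Lemma \ref{l:GK}, the remaining points contribute at most
\[
 CR^{-d}M^{|I|}\int_{\Lambda^+}(1+|\lambda|)^{2D-|I|}\br\lambda_R^{-d-1}\dd\lambda\leqslant C(M/R)^{|I|}.
\]
Since $|I|+|I^c|=r\geqslant3$, we get $\|\mathcal E\|_R\leqslant C(M/R)^3$. This proves \eqref{eq:goal} and the theorem.\qed

\section{Renormalization of the resolvent}\label{s:3}
In this section we invert a small perturbation of an isotropic operator up to the edge of its spectrum.

\subsection{Statement}
Fix a non-negative radial kernel $A_0$ of finite range with $\widehat A_0(0)=1$. We assume it irreducible and aperiodic on a building, and smooth and positive on the diagonal on a symmetric space. Let $t\geqslant1$ be an integer, $A=A_0^t$ and $L_0=\sqrt t$. The symbol of $A_0$ is the characteristic function of a compactly supported, centred, aperiodic law on $\Lambda$, with a smooth density if $\Lambda=\frakA$. Hence, uniformly in $t$, the function $\widehat A$ is an $L_0$-symbol and
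\begin{equation}\label{eq:A}
 1-|\widehat A|\geqslant c\min(1,t|\theta|^2)\geqslant c'|1-\widehat A|,\qquad\beta(A)=t\beta(A_0)>0.
\end{equation}
In particular $|\arg(1-\widehat A)|\leqslant\pi/2-3\vartheta$ for some $\vartheta>0$.

Fix a smooth function $\kappa$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a large $\tau\geqslant4$ and a small $b>0$, put
\begin{gather*}
 L_j=\tau^jL_0,\qquad\delta_j=\tau^{-2j},\qquad\kappa_{-1}=\kappa_0=1,\qquad\kappa_j(\theta)=\kappa(L_j|\theta|)\quad(j\geqslant1),\\
 \Delta_j=\{v\in\mathbb C:|v|\leqslant b\delta_j\},\qquad
 \Sigma_j=\{v\in\Delta_j:|v|\geqslant b\delta_{j+1}/4,\ |\arg v|\leqslant\pi/2+2\vartheta\}.
\end{gather*}
Note that $\kappa_j\kappa_{j+1}=\kappa_{j+1}$.

\begin{theorem}\label{t:RG}
There are $\tau,b,\varepsilon>0$, independent of $t$, with the following property. Let $Z(\zeta)$, $|\zeta|>1/2$, be a holomorphic family of kernels, real for real $\zeta$, with $\|Z(\zeta)\|_{L_0}\leqslant\varepsilon$. Put
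\[
 H(\zeta)=\zeta-A-Z(\zeta).
\]
Then there are $\varrho\in(3/4,5/4)$, numbers $\beta_1,\beta_2>0$, real kernels $U,U'$ with $\|U-1\|,\|U'-1\|\leqslant1/2$, and holomorphic families $\calG_j(v)$ on $\Delta_j$ and $\calG_j^\circ(v)$ on $\Sigma_j$, such that:
\begin{enumerate}[label=(\alph*)]
\item $H(\zeta)$ is invertible on $L^2(V)$ if $|\zeta|\geqslant\varrho$, $\zeta\neq\varrho$. It is also invertible if $v=\zeta-\varrho\in\Sigma_n$, and then
\[
 H(\zeta)^{-1}=\calG_0(v)+\dots+\calG_{n-1}(v)+\calG_n^\circ(v).
\]
\item $\|\calG_0\|_{L_0}\leqslant C$, and $|\calG_j|,|\calG^\circ_j|\leqslant CL_j^{2-d}\,\Xi\,\br\sigma_{L_j}^{-d}$ for $j\geqslant1$.
\item As $j\to\infty$, uniformly in $v$ and on $V\times V$,
\[
 \calG_j=UF_jU'+o(L_j^{2-d})\,\Xi,\qquad\calG^\circ_j=UF^\circ_jU'+o(L_j^{2-d})\,\Xi,
\]
where
\[
 F_j(v)=\frac{\kappa_j^2-\kappa_{j+1}^2}{\beta_1v+\beta_2|\theta|^2},\qquad F_j^\circ(v)=\frac{\kappa_j^2}{\beta_1v+\beta_2|\theta|^2}.
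\]
\item $H(\varrho)Ue_\omega=0$ for every $\omega\in\Omega$.
\end{enumerate}
\end{theorem}

The rest of the section is the proof. By Theorem \ref{t:avg} we can fix $\tau$ so that
\begin{equation}\label{eq:contr}
 \|\kappa_{j+1}W\kappa_{j+1}\|_{L_{j+1}}\leqslant\tfrac14\tau^{-2}\|W\|_{L_j}\qquad\text{whenever }\EE W=0,\ j\geqslant0.
\end{equation}
We also require that the ball of radius $3/\tau$ embeds in $\TT$. By \eqref{eq:A} we can then fix $b<\vartheta/16$ so that $16b\delta_j\leqslant\min(|1-\widehat A|,\beta(A)|\theta|^2)$ on the support of $1-\kappa_{j+2}$. From now on constants may depend on $\tau$ and $b$, and $\varepsilon$ is chosen last. Put $\varepsilon_j=2^{1-j}\varepsilon$.

\subsection{The induction}
Start from $R_0=\EE Z$ and $W_0=Z-R_0$. Given radial kernels $R_0,\dots,R_j$ and a kernel $W_j$, put $\rho_i=\widehat R_i(0)$ and define
\begin{gather*}
 E_j=\zeta-A-\sum_{i\leqslant j}R_i,\qquad m_j=\zeta-1-\sum_{i\leqslant j}\rho_i,\qquad M_j=\kappa_{j-1}\sum_{i\leqslant j}(R_i-\rho_i),\\
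 B_j=\frac{\kappa_{j-1}(1-\kappa_{j+2})}{m_j+1-A},\qquad Q_j=(1-\kappa_{j+1}^2)B_j(1-M_jB_j)^{-1},\qquad T_j=W_j(1-Q_jW_j)^{-1},\\
 R_{j+1}=\kappa_{j+1}^2\,\EE T_j,\qquad W_{j+1}=\kappa_{j+1}T_j\kappa_{j+1}-R_{j+1}.
\end{gather*}
The effective operator at scale $L_j$ is $E_j-W_j$, and $\EE W_j=0$. On the support of $\kappa_j$ we have $E_j=m_j+1-A-M_j$. So $Q_j$ inverts $E_j$ on the frequencies being removed:
\begin{equation}\label{eq:EQ}
 \kappa_jE_jQ_j=\kappa_j-\kappa_{j+1}^2.
\end{equation}

\begin{lemma}\label{l:ind}
Put $\zeta_{-1}=1$ and $O_{-1}=\{|\zeta-1|<1/2\}$. There are real numbers $\zeta_j$ and discs $O_j=\{|\zeta-\zeta_j|<2b\delta_j\}$, $j\geqslant0$, such that:
\begin{enumerate}
\item $R_j,W_j$ are holomorphic on $O_{j-1}$, real for real $\zeta$, and $\|R_j\|_{L_j},\|W_j\|_{L_j}\leqslant\varepsilon_j\delta_j$;
\item $m_j(\zeta_j)=0$, $|\zeta_j-\zeta_{j-1}|\leqslant2\varepsilon_j\delta_j$, and $O_j$ lies in the concentric disc $\frac12O_{j-1}$ of half the radius;
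\item on $O_j$ we have $|m_j'-1|\leqslant C\varepsilon$, $\|Q_j\|_{L_j}\leqslant C/\delta_j$ and $\|T_j\|_{L_j}\leqslant2\varepsilon_j\delta_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) holds for $j=0$. Assume (1) up to $j$, and (2) and (3) below $j$. Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
 |\rho_i'|\leqslant C\varepsilon_i,\qquad|\rho_i''|\leqslant C\varepsilon_i/\delta_i\qquad\text{on }\tfrac12O_{i-1}.
\end{equation}
Thus $|m_j'-1|\leqslant C\varepsilon$ on $\frac12O_{j-1}$. Also $m_j$ is real on the real axis, and $|m_j(\zeta_{j-1})|=|\rho_j(\zeta_{j-1})|\leqslant\varepsilon_j\delta_j$. This gives (2), and $|m_j|\leqslant4b\delta_j$ on $O_j$.

By the choice of $b$, the denominator of $B_j$ has modulus at least $c\delta_j$ on the support of the numerator. There its derivatives of order $l$ are $O(\delta_jL_j^l)$. So $\delta_jB_j$ is an $L_j$-symbol for $j\geqslant2$. For $j\leqslant1$ the same is true after subtracting the constant $(m_j+1)^{-1}$ from $B_j$. Hence $\|B_j\|_{L_j}\leqslant C/\delta_j$. By Lemma \ref{l:taylor} (or trivially, if $j\leqslant1$),
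\[
 \|M_j\|_{L_j}\leqslant C\sum_{i\leqslant j}(L_i/L_j)^2\varepsilon_i\delta_i\leqslant C\varepsilon\delta_j.
\]
The Neumann series for $Q_j$ and $T_j$ therefore converge. This gives (3), and also $\|T_j-W_j\|_{L_j}\leqslant C\varepsilon_j^2\delta_j$. Since $\EE W_j=0$, estimate \eqref{eq:contr} yields
\[
 \|R_{j+1}\|_{L_{j+1}}\leqslant C\varepsilon_j^2\delta_j,\qquad\|W_{j+1}\|_{L_{j+1}}\leqslant\tfrac14\varepsilon_j\delta_{j+1}+C\varepsilon_j^2\delta_j.
\]
Both are at most $\varepsilon_{j+1}\delta_{j+1}$ if $\varepsilon$ is small.
\end{proof}

Put $\varrho=\lim\zeta_j$ and $v=\zeta-\varrho$. Then $|\varrho-\zeta_j|\leqslant C\varepsilon_j\delta_j$. So $\varrho+\Delta_j\subset O_j$, and $m_j=v+O(\varepsilon\delta_j)$ for $v\in\Delta_j$.

\subsection{The inverse}
Let $U_0=U_0'=1$ and
\[
 U_{j+1}=U_j(1+\kappa_jQ_jT_j),\quad U'_{j+1}=(1+T_jQ_j\kappa_j)U'_j,\quad
 \calG_j=U_j\kappa_j(Q_j+Q_jT_jQ_j)\kappa_jU_j'.
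\]
The $j$-th factors differ from $1$ by $O(\varepsilon_j)$ in $\|\cdot\|_{L_j}$. Hence $\|U_j-1\|_{L_j},\|U'_j-1\|_{L_j}\leqslant C\varepsilon$. The factors are continuous in $\zeta$. So, uniformly for $v\in\Delta_j$, the kernels $U_j,U'_j$ converge in $\|\cdot\|$ to the infinite products $U,U'$ taken at $\zeta=\varrho$.

We claim that
\begin{equation}\label{eq:HU}
 HU_j\kappa_j=\kappa_j(E_j-W_j).
\end{equation}
This is clear for $j=0$. If it holds for $j$, then \eqref{eq:EQ} and the identity $W_j(1+Q_jT_j)=T_j$ give
\[
 HU_j\kappa_j(1+Q_jT_j)=\kappa_jE_j-\kappa_{j+1}^2T_j.
\]
Multiplying on the right by $\kappa_{j+1}$ gives \eqref{eq:HU} for $j+1$. Multiplying instead by $Q_j\kappa_jU_j'$ gives
\begin{equation}\label{eq:tele}
 H\calG_j=\kappa_j^2U_j'-\kappa_{j+1}^2U'_{j+1}.
\end{equation}

For $v\in\Sigma_n$, the choice of $\vartheta$ and the estimate $m_n=v+O(\varepsilon\delta_n)$ show that $|m_n+1-\widehat A|\geqslant c\delta_n$ on all of $\TT$. The $n$-th step can then be performed with $\kappa_{n+1}$ and $\kappa_{n+2}$ replaced by $0$, and with the same bounds. Let $\calG_n^\circ$ be the resulting version of $\calG_n$, so that $H\calG^\circ_n=\kappa_n^2U_n'$. By \eqref{eq:tele}, the sum in (a) is a right inverse of $H$. The same computation with all products reversed shows that it is a left inverse.

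This covers the points with $|\zeta|\geqslant\varrho$ and $0<|v|\leqslant b$. If $|\zeta|\geqslant\varrho$ and $|v|>b$, then \eqref{eq:A} and $|\varrho-1|\leqslant C\varepsilon$ give $|\zeta-\widehat A|\geqslant c$. So $H(\zeta)$ is invertible on $L^2(V)$ by a Neumann series. This proves (a).

Statement (b) follows from Lemma \ref{l:ind}, from Lemma \ref{l:symb} applied to $\kappa_j$, and from \eqref{eq:pt}. For (d), apply \eqref{eq:HU} to $e_\omega$ at $\zeta=\varrho$. Since $\kappa_je_\omega=e_\omega$ and $E_je_\omega=m_je_\omega$, we get $|HU_je_\omega|\leqslant C\delta_je_\omega$, and we let $j\to\infty$.

\subsection{The scaling limit}
It remains to prove (c). Put
\[
 \beta_1=1-\sum_{i\geqslant0}\rho_i'(\varrho),\qquad\beta_2=\beta(A)+\sum_{i\geqslant0}\beta(R_i(\varrho)),\qquad E_\infty=\beta_1v+\beta_2|\theta|^2.
\]
We have $|\beta(R_i)|\leqslant t\varepsilon_i$, so $\beta_1=1+O(\varepsilon)$ and $\beta_2=(1+O(\varepsilon))\beta(A)$. Let $v\in\Delta_j$. Then $m_j=\beta_1v+o(\delta_j)$, by \eqref{eq:cauchy} and $m_j(\varrho)=O(\varepsilon_j\delta_j)$. By Cauchy's estimate, $\beta(R_i(\zeta))-\beta(R_i(\varrho))=O(t\varepsilon_i\delta_j/\delta_i)$ for $i\leqslant j$. Lemma \ref{l:taylor}, applied to $A$ and to each $R_i$, now gives
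\[
 \|\kappa_j(E_j-E_\infty)\|_{L_j}\leqslant o(\delta_j)+C\tau^{-3j}+C\sum_{i\leqslant j}\tau^{3(i-j)}\varepsilon_i\delta_i=o(\delta_j).
\]
By \eqref{eq:EQ},
\[
 \kappa_j^2Q_j-F_j=Q_j\cdot\kappa_j(E_\infty-E_j)\cdot\frac{\kappa_j(1-\kappa_{j+2})}{E_\infty}.
\]
The last factor is $\delta_j^{-1}$ times an $L_j$-symbol. By \eqref{eq:pt} the product is $o(L_j^{2-d})\Xi$, and so is $\kappa_jQ_jT_jQ_j\kappa_j$. Since $|F_j|\leqslant CL_j^{2-d}\Xi$, we may finally replace $U_j,U_j'$ by $U,U'$ with an error of the same size. The proof for $\calG_j^\circ$ is identical, with $\kappa_{j+1}=\kappa_{j+2}=0$. This completes the proof of Theorem \ref{t:RG}.\qed

\section{Local limit theorem and Green function}\label{s:4}
We now return to random walks. Let $Y$ be the state space: $Y=\Gamma$ in Theorem \ref{th:A} and $Y=V$ in Theorem \ref{th:B}. Majorants and norms of kernels on $Y\times V$ and $V\times Y$ are defined through the orbit map, and \eqref{eq:alg} and \eqref{eq:pt} remain valid for compositions over $V$.

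\subsection{The resolvent of the walk}\label{ss:red}
In both cases we find a positive multiple $\tilde p$ of $p$ and a family $H$ as in Theorem \ref{t:RG} such that
\begin{equation}\label{eq:res}
 (\zeta-\tilde p)^{-1}=\calD(\zeta)+S(\zeta)H(\zeta)^{-1}S'(\zeta).
\end{equation}

\emph{Buildings.} Take $t=1$, $A_0=p_0/\widehat p_0(0)$, $\tilde p=p/\widehat p_0(0)$ and $Z=\tilde p-A_0$. Then \eqref{eq:res} holds with $\calD=0$ and $S=S'=1$.

\emph{Lattices.} Choose a symmetric kernel $A_0$ as in Section \ref{s:3}, and let $t=2l$. With $c_\Gamma=\operatorname{vol}(\Gamma\backslash G)^{1/2}$, put
\[
 J(\gamma,x)=c_\Gamma A_0^l(\gamma o,x),\qquad J'(x,\gamma)=c_\Gamma A_0^l(x,\gamma o).
\]
Then $J'J=A_0^{l-1}TA_0^{l-1}$, where $T(x,y)=c_\Gamma^2\sum_\gamma A_0(x,\gamma o)A_0(\gamma o,y)$. Unfolding the integral gives $\EE T=A_0^2$. By Theorem \ref{t:avg} with $L=1$ and $R=L_0$,
\[
 \|J'J-A\|_{L_0}\leqslant Ct^{-5/4}.
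\]
Fix $t$ so large that this is less than $\varepsilon/2$ and that the support of $\gamma\mapsto A(o,\gamma o)$ generates $\Gamma$. We let $\mu_0$ be the probability measure proportional to this function. Its transition kernel is a multiple of $JJ'$.

For $\mu$ on $B$, the corresponding multiple of $p$ is $\tilde p=JJ'+q$, where $q$ has bounded range and tends to $0$ as $\mu\to\mu_0$. Put
\[
 \calD=(\zeta-q)^{-1},\qquad S=\zeta\calD J,\qquad S'=J'\calD,\qquad H=\zeta-J'S.
\]
Then \eqref{eq:res} is the usual formula for the inverse of $\calD^{-1}-JJ'$, and
\begin{equation}\label{eq:inter}
 (\zeta-\tilde p)S=JH.
\end{equation}
Given any $C_0$, the Neumann series shows that $|\zeta\calD-1|\leqslant o(1)e^{-C_0|\sigma|}$ as $\mu\to\mu_0$, uniformly for $|\zeta|>1/2$. Hence $S-J$, $\zeta S'-J'$ and $J'S-J'J$ satisfy bounds of the same form and tend to $0$ in $\|\cdot\|_{L_0}$. For $\mu$ close to $\mu_0$, Theorem \ref{t:RG} therefore applies to $Z=J'S-A$.

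\smallskip
From now on the two cases are treated together. We write $p$ for $\tilde p$; this rescales $\varrho$ and does not change $G_\varrho$. Put
\[
 \mathsf U=S(\varrho)U,\qquad\mathsf U'=U'S'(\varrho),\qquad
 \psi(x,\omega)=\frac{(\mathsf Ue_\omega)(x)}{e_\omega(x)},\qquad\psi'(y,\omega)=\frac{(e_\omega\mathsf U')(y)}{e_\omega(y)}.
\]
These functions are $\Gamma$-invariant. By \eqref{eq:alg} they are uniform limits of continuous functions. They are bounded above and below by positive constants. Indeed, $Ue_\omega/e_\omega$ and $e_\omega U'/e_\omega$ lie in $[1/2,3/2]$, and $S(\varrho),S'(\varrho)$ are as close as we wish to restrictions of non-zero non-negative radial kernels. By \eqref{eq:nu},
\begin{equation}\label{eq:Xip}
 \mathsf U\,\Xi\,\mathsf U'=\Xi_p\asymp\Xi.
\end{equation}
The kernels $\calD$ and $S$ are $O(\Xi\br\sigma_{L_0}^{-d})$. So Theorem \ref{t:RG} and \eqref{eq:pt} give, for $v\in\Delta_j$,
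\begin{equation}\label{eq:pieces}
 |S\calG_jS'|\leqslant CL_j^{2-d}\,\Xi\,\br\sigma_{L_j}^{-d}\quad(j\geqslant0),\qquad S\calG_jS'=\mathsf UF_j\mathsf U'+o(L_j^{2-d})\,\Xi.
\end{equation}
The same holds for $\calG_j^\circ$ on $\Sigma_j$, $j\geqslant1$.

\subsection{Proof of (i)}
Fix $x,y\in Y$ and let $g(\zeta)=(\zeta-p)^{-1}(x,y)$. By \ref{S2}, the quotient $F_j/\Xi$ is $O(L_j^{2-d})$ everywhere, and it equals $\int F_j\dd\pi+o(L_j^{2-d})$ at bounded distance from the diagonal. Dominated convergence, \eqref{eq:Xip} and \eqref{eq:pieces} give
\[
 S\calG_jS'(x,y)=\Xi_p(x,y)\int_\TT F_j(v)\dd\pi+o(L_j^{2-d})
\]
uniformly on $\Delta_j$, and likewise for $\calG_j^\circ$ on $\Sigma_j$. The errors are holomorphic in $v$.

Let $v\to0$ with $|\arg v|\leqslant\pi/2+\vartheta$, and choose $n$ with $b\delta_{n+1}/2\leqslant|v|\leqslant b\delta_n/2$. Then $v$ is at distance at least $c\delta_j$ from the boundary of $\Delta_j$ for $j<n$, and at least $c\delta_n$ from that of $\Sigma_n$. By Cauchy's estimates, the $d$-th derivatives of the errors add up to
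\[
 O(1)+\sum_{1\leqslant j\leqslant n}o(L_j^{2+d})=o(|v|^{-1-d/2}).
\]
The main terms telescope. By \eqref{eq:res}, \ref{S2} and scaling,
\begin{align*}
 (-1)^dg^{(d)}(\varrho+v)&=\Xi_p(x,y)\int_\TT\frac{d!\,\beta_1^d\,\kappa_1^2\dd\pi}{(\beta_1v+\beta_2|\theta|^2)^{d+1}}+o(|v|^{-1-d/2})\\
 &=(c+o(1))\,\Xi_p(x,y)\,v^{-1-d/2},
\end{align*}
where $c>0$ does not depend on $x,y$. In the variable $z=\varrho/\zeta$,
\[
 (-1)^d\zeta^{d+1}g^{(d)}(\zeta)=\sum_{n\geqslant0}(n+1)\cdots(n+d)\,\varrho^{-n}p(n;x,y)\,z^n.
\]
By Theorem \ref{t:RG}(a), this function is holomorphic in a disc of radius greater than $1$ from which a sector $|\arg(z-1)|\leqslant\vartheta'<\pi/2$ is removed. As $z\to1$ in that domain, it is equivalent to $c'\,\Xi_p(x,y)(1-z)^{-1-d/2}$. By the transfer theorem of Flajolet and Odlyzko \cite{FO}, its coefficients are equivalent to $c''\,\Xi_p(x,y)\,n^{d/2}$. This is (i). In particular, $\varrho$ is the spectral radius of the walk.\qed

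\subsection{Proof of (ii)}
Let $\zeta$ decrease to $\varrho$ in \eqref{eq:res}. Monotone convergence on the left and \eqref{eq:pieces} on the right give
\[
 \varrho^{-1}G_\varrho=\calD+\sum_{j\geqslant0}S\calG_jS',
\]
where everything is evaluated at $v=0$. Let $\ell=|\sigma(x,y)|\to\infty$. Fix $\Theta>1$ and let $\mathcal J=\{j:\ell/\Theta\leqslant L_j\leqslant\Theta\ell\}$, a set of bounded cardinality. Then
\[
 \sum_{j\notin\mathcal J}L_j^{2-d}(1+\ell/L_j)^{-d}\leqslant C\Theta^{-2}\ell^{2-d}.
\]
With $F=\sum_{j\in\mathcal J}F_j(0)$, estimate \eqref{eq:pieces} therefore gives
\[
 \varrho^{-1}G_\varrho(x,y)=\mathsf UF\mathsf U'(x,y)+\big(O(\Theta^{-2})+o(1)\big)\ell^{2-d}\,\Xi(x,y).
\]
The full sum $\sum_{j\geqslant1}F_j(0)$ has symbol $\kappa_1^2/(\beta_2|\theta|^2)$. By Lemmas \ref{l:symb} and \ref{l:free}, we have $|F|\leqslant C_\Theta\ell^{2-d}\Xi$ everywhere, and
\[
 F(\lambda)=\big(c+O(\Theta^{-2})+o(1)\big)\ell^{2-d}\,\Xi(\lambda)\qquad\text{if }\big||\lambda|-\ell\big|\leqslant2\sqrt\ell.
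\]
The parts of $\mathsf U$ and $\mathsf U'$ supported on $|\sigma|>\sqrt\ell$ tend to $0$ in norm. By \eqref{eq:pt} and \eqref{eq:Xip},
\[
 \varrho^{-1}G_\varrho(x,y)=\big(c+O(\Theta^{-2})+o(1)\big)\ell^{2-d}\,\Xi_p(x,y),
\]
uniformly in $x,y$. Letting $\Theta\to\infty$ proves (ii).\qed

\section{Martin compactification}\label{s:5}
In this section we read off the potential theory from (ii). As in the isotropic case, we combine a uniqueness statement with a convergence statement.

\subsection{Uniqueness of representing measures}
The function $K_\omega$ is proportional to $\mathsf Ue_\omega$. It is $\varrho$-harmonic by Theorem \ref{t:RG}(d), together with \eqref{eq:inter} in the lattice case. It depends continuously on $\omega$. The invariance of $\psi$ gives $K_{\gamma\omega}(\gamma x)=K_{\gamma\omega}(\gamma o)K_\omega(x)$, which is the equivariance in (iii).

\begin{lemma}\label{l:inj}
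If a finite signed measure $\mathsf m$ on $\Omega$ satisfies $\int e_\omega\,\mathsf m(\mathrm d\omega)=0$ on $V$, or $\int K_\omega\,\mathsf m(\mathrm d\omega)=0$ on $Y$, then $\mathsf m=0$.
\end{lemma}
\begin{proof}
Fix a regular $\lambda\in\Lambda^+$. For each $\omega$, the measure $\Xi(n\lambda)^{-1}e_\omega(ka_{n\lambda}o)\dd k$ is a probability measure on $K$. By \ref{S1} and Lemma \ref{l:GK}, it gives mass $O(M/n)$ to the set where $\mathsf d_i(k\omega_0,\omega)>e^{-M}$. Hence for every continuous $f$ on $\Omega$,
\[
 \Xi(n\lambda)^{-1}\int_Kf(k\omega_0)\,e_\omega(ka_{n\lambda}o)\dd k\longrightarrow f(\omega)
\]
uniformly in $\omega$. Integrating against $\mathsf m$ settles the first case.

In the second case put $f=\int e_\omega\,\psi(o,\omega)^{-1}\mathsf m(\mathrm d\omega)$. All the compositions below converge absolutely by \eqref{eq:alg}. We have $S(\varrho)Uf=0$ by assumption, and $H(\varrho)Uf=0$ by Theorem \ref{t:RG}(d). Either $S=1$ or $H(\varrho)+J'S(\varrho)=\varrho$, so $Uf=0$. Since $\|U-1\|<1$, we get $f=0$, and the first case applies.
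\end{proof}

\subsection{Proof of (iii) and (iv)}
By Lemma \ref{l:inj}, the map $\mathsf m\mapsto\int K_\omega\,\mathsf m(\mathrm d\omega)$ is an affine homeomorphism from the space of probability measures on $\Omega$ onto a compact convex set $\mathcal H$ of positive $\varrho$-harmonic functions. By \eqref{eq:nu},
\[
 \frac{\Xi_p(x,y)}{\Xi_p(o,y)}=\int_\Omega K_\omega(x)\,\mathsf m_y(\mathrm d\omega).
\]
By (ii), the Martin kernel $K_\varrho(x,y)$ is equivalent to this quantity as $y\to\infty$, for each $x$. This proves (iv), and shows that the Martin boundary is contained in $\mathcal H$.

Every positive $\varrho$-harmonic function with value $1$ at $o$ is an average of points of the Martin boundary \cite[Section 24]{Wo}, so it lies in $\mathcal H$. The minimal ones are the extreme points of $\mathcal H$. These are the images of the Dirac measures, that is, the functions $K_\omega$. This proves (iii) and completes the proofs of Theorems \ref{th:A} and \ref{th:B}.\qed

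\begin{remark}
Suppose that $y_n\to\infty$ converges in the maximal Furstenberg compactification. Then $\Xi(\cdot,y_n)/\Xi(o,y_n)$ converges, by \cite[Chapter VII]{GJT} and \cite[Section 7.4]{RT}. By Lemma \ref{l:inj}, the measures $\nu_{o,y_n}/\Xi(o,y_n)$ converge to some $\mathsf m^0$. Every cluster value of $(\mathsf m_{y_n})$ has a density with respect to $\mathsf m^0$ that is bounded above and below. In particular, if $y_n$ tends to a chamber $\omega$, then $\mathsf m^0=\delta_\omega$ and $K_\varrho(\cdot,y_n)\to K_\omega$.
\end{remark}

\end{document}
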